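\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gs}{\mathfrak{s}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\End}{End}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
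\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Square Root Domains for Arbitrary Gauge Fields]{Square Root Domains of Elliptic Operators with Arbitrary Magnetic and Yang--Mills Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Kato's square root problem for $\nabla^*A\nabla$, where $\nabla$ is an arbitrary metric connection on a Hermitian vector bundle over a complete manifold with Ricci curvature bounded below, and $A$ is bounded, measurable, complex, and pointwise elliptic. The constants do not depend on the connection, and nothing is assumed about its curvature or about the injectivity radius. In $\bbR^n$ this gives the Kato estimate for every magnetic potential in $L^2_{\rm loc}$, abelian or not.

The same argument applies to Dirac operators and to differential forms when the Weitzenb\"ock term is bounded below.
\end{abstract}

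\maketitle

\section{Introduction}\label{s1}

This paper determines the square root domain of a uniformly elliptic operator in divergence form which is coupled to an arbitrary magnetic field or, more generally, to an arbitrary metric connection on a Hermitian vector bundle.

To describe the problem, let $D$ be a closed, densely defined operator between Hilbert spaces, let $A$ be bounded and strictly accretive, and let $L=D^*AD$. Kato's square root problem \cite{Ka61} asks whether
\begin{equation}\label{kato}
\dom\big(L^{1/2}\big)=\dom\big((L^*)^{1/2}\big)=\dom(D).
\end{equation}
This is false in general \cite{Mc72}. It is true if $D$ is the gradient in $\bbR^n$ and $A$ is a multiplication operator \cite{AHLMT02}, \cite{AHMT01}.

Here $D$ will be a covariant derivative. The model case is the Dirichlet realization in $L^2(\Omega)^N$, with $\Omega\subseteq\bbR^n$ open, of
\begin{equation}\label{model}
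L=-\sum_{j,k=1}^n(\partial_j-ia_j)A_{j,k}(\partial_k-ia_k)+V.
\end{equation}
The $a_j$ are Hermitian $N\times N$ matrices with entries in $L^2_{\rm loc}(\Omega)$, and $V\in L^1_{\rm loc}(\Omega)$ satisfies $|\arg V|\le\theta<\pi/2$. We prove \eqref{kato} together with
\begin{equation}\label{modelest}
C^{-1}\big\|L^{1/2}u\big\|\le\sum_{j=1}^n\|(\partial_j-ia_j)u\|+\big\||V|^{1/2}u\big\|\le C\big\|L^{1/2}u\big\|,
\end{equation}
where $C$ depends only on $n$, $N$, $\theta$, and the ellipticity constants (Corollary \ref{cEuclid}). The field may be arbitrarily strong and rough, and it may have Aharonov--Bohm singularities on $\partial\Omega$. This is a special case of our main result, Theorem \ref{tMain}, which treats every metric connection over a complete Riemannian manifold with Ricci curvature bounded below.

The square root problem was solved on compact manifolds in \cite{AKM06}, and on Euclidean submanifolds with bounded second fundamental form in \cite{Mo12}. The closest earlier result is that of Bandara and McIntosh \cite{BM16} for vector bundles. They average sections in local frames, and they require trivializations of uniform size with bounded connection coefficients, as well as a $W^{2,2}$-estimate for $\nabla^*\nabla$. For functions, Auscher, Morris, and Ros\'en \cite{AMR22} reduced the geometric assumptions to lower bounds on the Ricci curvature and the injectivity radius. Bandara \cite{Ba16} had suggested that the latter bound should be unnecessary, and our result confirms this for pointwise elliptic coefficients. For potentials and rough boundaries in the absence of a magnetic field we refer to \cite{Ba20}, \cite{BEH20}, \cite{BR26}, and to the preprint \cite{BO19}, which addresses arbitrary $\Omega$ and $V$; none of these is used below. We carry $\Omega$ and $V$ along because they cause no extra work. Our contribution is the removal of the hypotheses on the connection. We know of no earlier result for general fields, even for $N=1$ and $\Omega=\bbR^2$. On the other hand, we assume pointwise ellipticity, whereas \cite{AMR22}, \cite{BM16}, \cite{GHN15} only need a G\aa rding inequality, and we do not consider Neumann conditions.

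Our argument bears some resemblance to the stability method of Gesztesy, Hofmann, and Nichols \cite{GHN15}, \cite{GHN16}. They write the operator as a form sum $T_0+_{\mathfrak q}W$, where \eqref{kato} is known for $T_0$, compare the two resolvents at each energy, and integrate. A scalar Sobolev inequality makes $W$ infinitesimally form bounded, with power decay in the energy. A magnetic potential cannot play the role of $W$, since it need not be form bounded. We keep the field in $T_0$, take $T_0$ self-adjoint, and regard $\Im A$ as the additive perturbation. This perturbation has full order and gives no decay. However, once the problem is localized to a ball, the scalar inequality (in its heat kernel form) shows that only a bounded number of dimensions can obstruct the estimate, whatever the field. The resolvent identity, used with slightly more than that many coupling constants, eliminates them.

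Two ideas are borrowed. The recovery of one value of a parameter from others through rational functions of bounded degree appears in the matrix Carleson embedding theorem of Culiuc and Treil \cite{CT19}. The telescoping of minimal energies over scales is familiar from quantitative homogenization \cite{AKM19}.

Section \ref{s2} reduces \eqref{kato} to an inequality at a single scale. This inequality is proved for covariant derivatives in Section \ref{s3}, and for Dirac operators and the exterior derivative in Section \ref{s4}.

We close with our notation. Scalar products are linear in the second argument. A \emph{bundle} is a smooth Hermitian vector bundle of finite rank. The spaces $L^2(F)$ and $C_0^\infty(F)$ consist of sections of $F$, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2$. For a weight $w$ we write $(f,g)_w=\int\langle f,g\rangle w$, with norm $\|\cdot\|_w$ and associated space $L^2_w$. The Riemannian measure is denoted by $dx$ or $|\cdot|$, geodesic balls by $B(x,r)$, and the Laplace--Beltrami operator by $\Delta\le0$. Finally, $\Re A=(A+A^*)/2$ and $\Im A=(A-A^*)/(2i)$.

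\section{Additive Perturbations and a Criterion \\ for the Square Root Property}\label{s2}

In this section we derive \eqref{kato} from a weighted inequality which is allowed to fail in finitely many directions. We begin with the abstract part of the argument.

\begin{definition}\label{dDim}
An inequality for the elements of a vector space holds \emph{up to $k$ dimensions} if it holds on a subspace of codimension at most $k$.
\end{definition}

\begin{remark}\label{rDim}
Such inequalities can be pulled back by linear maps, and they can be combined at the cost of adding the codimensions. Moreover, let $\gs$ be a bounded symmetric form on a Hilbert space $\cY$, and let $\cY_0$ be a dense subspace. Then $\gs(y,y)\le0$ holds in $\cY$ up to $k$ dimensions if and only if $\gs$ is not positive definite on any $(k+1)$-dimensional subspace of $\cY_0$. For $\cY_0=\cY$ this follows from the spectral theorem. The general case follows because positive definiteness survives a small perturbation of a finite basis. In particular, it suffices to verify such an inequality in $\cY_0$.
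\end{remark}

The next lemma is our stability result for additive perturbations.

\begin{lemma}\label{lPert}
Let $\gamma$ be a seminorm on a Hilbert space $\cY$ such that $\gamma(y)\le\|y\|_{\cY}$ for all $y$, and $\|y\|_{\cY}\le K\gamma(y)$ up to $k$ dimensions. Let $T_0,T_1$ be bounded operators in $\cY$, let $g_0,g_1\in\cY$, and let $z_*,z_0,\dots,z_{k+1}\in\bbC$ be distinct. Suppose that $\|T_1\|\le K$, that $T_0+z_*T_1$ has an inverse of norm at most $K$, and that
\begin{equation}
(T_0+z_jT_1)y_j=g_0+z_jg_1,\quad j\in\{*,0,\dots,k+1\}.
\end{equation}
Then $\gamma(y_*)\le C\max_{0\le j\le k+1}\gamma(y_j)$, where $C$ depends only on $k$, $K$, and the points $z_*,z_0,\dots,z_{k+1}$.
\end{lemma}

\begin{proof}
Denote the maximum by $\gamma_0$. Let $Q$ be the closed disk with center $z_*$ and radius $\frac12\min\{K^{-2},|z_0-z_*|,\dots,|z_{k+1}-z_*|\}$. For $z\in Q$, the operator $T(z)=T_0+zT_1$ satisfies $\|T(z)^{-1}\|\le2K$. The function $y(z)=T(z)^{-1}(g_0+zg_1)$ is holomorphic near $Q$, and the resolvent identity reads
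\begin{equation}\label{resid}
\frac{y(z)-y_j}{z-z_j}=T(z)^{-1}(g_1-T_1y_j),\quad 0\le j\le k+1.
\end{equation}
Choose a unit vector $c\in\bbC^{k+2}$ such that $\sum_jc_j=0$ and $\sum_jc_jy_j$ lies in the subspace on which $\|\cdot\|_{\cY}\le K\gamma$. This is possible because these are at most $k+1$ linear conditions. Then $\|\sum_jc_jy_j\|_{\cY}\le C\gamma_0$. With $\phi_c(z)=\sum_jc_j(z-z_j)^{-1}$, \eqref{resid} gives
\begin{equation}
\phi_c(z)y(z)=\sum_j\frac{c_jy_j}{z-z_j}-T(z)^{-1}T_1\sum_jc_jy_j.
\end{equation}
Hence $|\phi_c(z)|\,\gamma(y(z))\le C\gamma_0$ on $Q$.

For each unit vector $c$ the rational function $\phi_c$ is nonzero, so it has no zeros on some circle in $Q$ centered at $z_*$. A positive lower bound on that circle persists for nearby $c$. By compactness of the unit sphere, the circle can always be chosen so that $|\phi_c|\ge b$ on it, with $b>0$ independent of $c$. Since $y_*$ is the mean of $y(z)$ over the circle, $\gamma(y_*)\le Cb^{-1}\gamma_0$.
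\end{proof}

We turn to the geometric setting.

\begin{definition}\label{dConn}
A \emph{metric connection} on a bundle $F$ is an expression $\nabla=\nabla^0+\alpha$, where $\nabla^0$ is a smooth connection compatible with the Hermitian metric, and $\alpha$ is an $L^2_{\rm loc}$ one-form with values in the skew-Hermitian endomorphisms of $F$. The domain of the closure of $\nabla|_{C_0^\infty(F)}$ in $L^2$ is denoted by $W_0^{1,2}(F)$.
\end{definition}

The closure exists because the formal adjoint maps $C_0^\infty$ into $L^2$. For $\zeta\in C_0^\infty(F)$ one has
\begin{equation}\label{diamag}
d|\zeta|^2=2\Re\langle\zeta,\nabla\zeta\rangle,\qquad\big|d|\zeta|\big|\le|\nabla\zeta|\quad\text{a.e.}
\end{equation}

\begin{hypothesis}\label{hSet}
$(i)$ $M$ is a complete, connected Riemannian manifold without boundary, of dimension $n\ge2$, with $\Ric\ge-\kappa^2$ for some $\kappa\ge0$. The set $\Omega\subseteq M$ is nonempty and open.\\
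$(ii)$ $E$ and $G$ are bundles over $\Omega$, and $D$ is a closed, densely defined operator from $L^2(E)$ to $L^2(G)$. If $\chi\in C^1(M)$ is real-valued and $\chi$, $d\chi$ are bounded, then $\chi\dom(D)\subseteq\dom(D)$ and
\begin{equation}\label{leibniz}
|D(\chi u)-\chi Du|\le|d\chi|\,|u|\ \text{ a.e.},\quad u\in\dom(D).
\end{equation}
$(iii)$ $F$ is a subbundle of $G$ with a metric connection $\nabla$, and $P$ is the orthogonal projection of $G$ onto $F$.\\
$(iv)$ $A$ is a measurable section of $\End(G)$ with $\Re A\ge\lambda$ and $|A|\le\Lambda$ a.e., where $0<\lambda\le1\le\Lambda$. We denote by $L=D^*AD$ the m-sectorial operator associated with the form $(Df,ADg)$, $f,g\in\dom(D)$.
\end{hypothesis}

We record two known results. The first collects standard properties of the heat kernel $p_s$ of $M$: stochastic completeness, the Li--Yau inequality, Gaussian bounds, and Bishop--Gromov comparison.

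\begin{proposition}[\cite{LY86}, \cite{Sa92}]\label{pHeat}
Assume Hypothesis \ref{hSet}\,$(i)$ with $\kappa\le1$. Then $\int_Mp_s(x,x')\,dx=1$, and there is $C=C(n)$ such that
\begin{align}
&|d_{x'}p_s|^2/p_s\le2\partial_sp_s+(2n/s+C)p_s,\quad s>0,\label{liyau}\\
&p_s(x,x')\le\frac{Ce^{-\dist(x,x')^2/(Cs)}}{|B(x,s^{1/2})|},\quad p_s(x,x)\ge\frac{1}{C|B(x,s^{1/2})|},\quad0<s\le8n.\label{gauss}
\end{align}
Moreover, $|B(x,R)|\le C(n,R)\rho^{-n}|B(x,\rho)|$ for $0<\rho\le R$.
\end{proposition}

\begin{theorem}[McIntosh \cite{Mc86}, see also {\cite[Ch.~7]{Ha06}}]\label{tMc}
There is an absolute constant $C$ such that every m-accretive operator $T$ in a Hilbert space satisfies
\begin{equation}
\big\|T^{1/2}u\big\|^2\le C\int_0^\infty\big\|tT(I+t^2T)^{-1}u\big\|^2\,\frac{dt}{t},\quad u\in\dom(T).
\end{equation}
\end{theorem}

We localize by means of the integral kernel of $(I-r^2\Delta)^{-m}$,
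\begin{equation}\label{weight}
w_{r,x}=\frac1{(m-1)!}\int_0^\infty s^{m-1}e^{-s}p_{r^2s}(x,\cdot\,)\,ds,\qquad m=2n+1.
\end{equation}
Throughout, $x\in M$ and $0<r<1/\kappa$, with $1/0=\infty$.

\begin{lemma}\label{lWeight}
Assume Hypothesis \ref{hSet}\,$(i)$. Then the following hold:\\
$(i)$ One has $\int_Mw_{r,x}\,dx=1$ identically on $M$. There is a Markov kernel $\pi_r$ which preserves $dx$ and satisfies $w_{r,x}=\int_Mw_{r/2,x'}\,\pi_r(x,dx')$.\\
$(ii)$ The function $w=w_{r,x}$ is positive, bounded, and of class $C^3$. There are $c_n,R_n\ge1$, depending only on $n$, such that
\begin{equation}\label{wbounds}
r|dw|\le c_nw,\qquad r^2|\Delta w|\le c_n^2w\quad\text{on $M$},
\end{equation}
and $r^2\Delta w\ge w/2$ outside $B(x,R_nr)$.
\end{lemma}

\begin{proof}
$(i)$ The first claim is stochastic completeness. For the second, use
\[
(I-r^2\Delta)^{-m}=\big[\tfrac14I+\tfrac34(I-r^2\Delta)^{-1}\big]^m\big(I-(r/2)^2\Delta\big)^{-m}.
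\]
The first factor on the right is an average of the operators $e^{s\Delta}$, $s\ge0$, with respect to a probability measure. We let $\pi_r$ be its kernel.

$(ii)$ After rescaling the metric we may assume $r=1$ and $\kappa\le1$. By Proposition \ref{pHeat} and the maximum principle, $p_s(x,\cdot\,)\le C\max\{1,s^{-n/2}\}/|B(x,1)|$, so $w$ is bounded. Since $(I-\Delta)^mw=\delta_x$, elliptic regularity gives $w\in W^{2m-n,2}_{\rm loc}\subset C^3$.

Let $\widetilde w$ be given by \eqref{weight} with $m-1$ in place of $m$, so that $\Delta w=w-\widetilde w$. The Cauchy--Schwarz inequality, \eqref{liyau}, and an integration by parts in $s$ yield
\[
\frac{|dw|^2}{w}\le\frac1{(m-1)!}\int_0^\infty s^{m-1}e^{-s}\frac{|dp_s|^2}{p_s}\,ds\le2(w-\widetilde w)+\frac{2n}{m-1}\widetilde w+Cw.
\]
As $m-1=2n$, this says $|dw|^2/w+\widetilde w\le(2+C)w$, which proves \eqref{wbounds}.

Now let $\rho=\dist(x,x')$ and split the integral for $\widetilde w(x')$ at $s=8n$. The part $s\ge8n$ is at most $w(x')/4$, because $(m-1)/s\le1/4$ there. The other part is at most $Ce^{-\rho^2/C}/|B(x,1)|$ by Proposition \ref{pHeat}. On the other hand, \eqref{wbounds} and \eqref{gauss} give
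\[
w(x')\ge e^{-c_n\rho}w(x)\ge C^{-1}e^{-c_n\rho}/|B(x,1)|.
\]
Thus $\widetilde w(x')\le w(x')/2$ once $\rho\ge R_n$.
\end{proof}

For $w=w_{r,x}$, let $W^{1,2}_w(F)$ be the completion of $C_0^\infty(F)$ with respect to
\[
(\psi,\zeta)_{1,w}=(\psi,\zeta)_w+r^2(\nabla\psi,\nabla\zeta)_w.
\]
By Lemma \ref{lWeight}\,$(ii)$, this space equals $w^{-1/2}W_0^{1,2}(F)$ and contains $W_0^{1,2}(F)$. Define $S\colon L^2_w(F)\to W^{1,2}_w(F)$ by
\begin{equation}\label{defS}
(\psi,Sh)_{1,w}=(\psi,h)_w,\quad\psi\in W^{1,2}_w(F).
\end{equation}
Then $\|Sh\|_{1,w}\le\|h\|_w$, and $0\le S\le I$ as an operator in $L^2_w(F)$. Moreover,
\begin{equation}\label{minS}
\min_{\zeta\in W^{1,2}_w(F)}\big[\|h-\zeta\|_w^2+r^2\|\nabla\zeta\|_w^2\big]=(h,(I-S)h)_w,
\end{equation}
with the minimum attained at $\zeta=Sh$.

\begin{hypothesis}\label{hScale}
There are $k\in\bbN$ and $K>0$ such that, for every $w=w_{r,x}$, the inequality
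\begin{equation}\label{scale}
\|Dy\|_w^2\le K^2r^2\big(\|Ly\|_w^2+\|\nabla SPDy\|_w^2\big),\quad y\in\dom(L),
\end{equation}
holds up to $k$ dimensions. The same is true with $L^*=D^*A^*D$ in place of $L$.
\end{hypothesis}

\begin{theorem}\label{tCrit}
Assume Hypotheses \ref{hSet} and \ref{hScale}. Then \eqref{kato} holds, and
\begin{equation}\label{est}
C^{-1}\big(\|Du\|+\kappa\|u\|\big)\le\big\|L^{1/2}u\big\|+\kappa\|u\|\le C\big(\|Du\|+\kappa\|u\|\big),\quad u\in\dom(D),
\end{equation}
where $C$ depends only on $n$, $\lambda$, $\Lambda$, $k$, and $K$.
\end{theorem}

\begin{proof}
Fix $u\in\dom(D)$ and set
\[
f=Du,\qquad\e=\frac{\lambda}{2c_n\Lambda},\qquad A_z=\Re A+z\Im A,\qquad Z=\Big[0,\frac{\lambda}{2\Lambda}\Big].
\]
Then $A_{-i}=A^*$. For $z\in Z$, $A_z$ is Hermitian and $\lambda/2\le A_z\le2\Lambda$.

\smallskip
\emph{Step 1. Self-adjoint problems.} Fix $z\in Z$ and $\mu\in[1,2]$. For $w=w_{r,x}$ and $\tau>0$ let
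\begin{equation}\label{defJ}
\begin{split}
J(w,\tau)=\inf\Big\{&(f-Dy,A_z(f-Dy))_w+\mu\|PDy-\zeta\|_w^2\\
&+\tau^2\big(\e^2\|Ly\|_w^2+\mu\|\nabla\zeta\|_w^2\big)\Big\},
\end{split}
\end{equation}
where $y\in\dom(L)$ and $\zeta\in C_0^\infty(F)$. Since the weights are bounded, a fixed countable set of pairs $(y,\zeta)$ suffices, so $J$ is measurable in $(r,x,\tau)$. Clearly $J$ is nondecreasing in $\tau$, and $0\le J\le2\Lambda\|f\|_w^2$. The expression in braces is linear in $w$, so Lemma \ref{lWeight}\,$(i)$ gives
\begin{equation}\label{concave}
J(w_{r,x},r/2)\ge\int_MJ(w_{r/2,x'},r/2)\,\pi_r(x,dx').
\end{equation}
Put
\[
\Theta_{z,\mu}(r,x)=J(w_{r,x},r)-J(w_{r,x},r/2)\ge0,\qquad\Phi(r)=\int_MJ(w_{r,x},r)\,dx.
\]
Then $0\le\Phi\le2\Lambda\|f\|^2$, and \eqref{concave} implies $\int_M\Theta_{z,\mu}(r,x)\,dx\le\Phi(r)-\Phi(r/2)$. The right-hand side telescopes when integrated against $dr/r$, and we obtain
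\begin{equation}\label{telescope}
\int_0^{1/\kappa}\!\!\int_M\Theta_{z,\mu}(r,x)\,dx\,\frac{dr}{r}\le2\Lambda\log(2)\,\|f\|^2.
\end{equation}

\smallskip
\emph{Step 2. Two additive perturbations.} Fix $w=w_{r,x}$ and put $t=\e r$. Let $\cY$ be the closure of $\{(Dy,tLy)\,|\,y\in\dom(L)\}$ in $L^2_w(G)\oplus L^2_w(E)$. We continue to write $Dy$ and $tLy$ for the components of $y\in\cY$. Define
\[
\gamma(y)^2=t^2\|Ly\|_w^2+r^2\|\nabla SPDy\|_w^2\le\|y\|_{\cY}^2.
\]
By \eqref{scale} and Remark \ref{rDim}, $\|y\|_{\cY}^2\le(1+K^2\e^{-2})\gamma(y)^2$ holds in $\cY$ up to $k$ dimensions.

For $z\in Z\cup\{-i\}$ and $\mu\in[0,2]$, consider the bounded form on $\cY$ given by
\[
\gb_{z,\mu}(\varphi,y)=(D\varphi,A_zDy)_w+t^2(L\varphi,Ly)_w+\mu(PD\varphi,(I-S)PDy)_w.
\]
It satisfies $\Re\gb_{z,\mu}(y,y)\ge\frac\lambda2\|y\|_{\cY}^2$. By the Lax--Milgram lemma there is a unique $y_{z,\mu}\in\cY$ with
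\begin{equation}\label{galerkin}
\gb_{z,\mu}(\varphi,y_{z,\mu})=(D\varphi,A_zf)_w,\quad\varphi\in\cY.
\end{equation}

Let $z\in Z$ and $\mu\in[1,2]$. By density, the infimum in \eqref{defJ} may be taken over $\cY\times W^{1,2}_w(F)$. For $\tau=r$, minimize first over $\zeta$ using \eqref{minS}. The Euler--Lagrange equation of the remaining problem is \eqref{galerkin}. Hence $J(w,r)$ is attained at the pair $(y_{z,\mu},SPDy_{z,\mu})$. Using this pair as a competitor for $J(w,r/2)$ gives
\begin{equation}\label{gain}
\tfrac34\gamma(y_{z,\mu})^2\le\Theta_{z,\mu}(r,x).
\end{equation}

Let $z_0,\dots,z_{k+1}$ and $\mu_0,\dots,\mu_{k+1}$ be the equidistant partitions of $Z$ and $[1,2]$. Equation \eqref{galerkin} is affine in $\mu$ and in $z$. We apply Lemma \ref{lPert} in the variable $\mu$, with $z=z_j$ fixed and $\mu_*=0$. We then apply it in the variable $z$, with $\mu=0$ and $z_*=-i$. Writing $y_*=y_{-i,0}$ and using \eqref{gain}, we find
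\begin{equation}\label{extrap}
\gamma(y_*)^2\le C\max_j\gamma(y_{z_j,0})^2\le C\max_{j,l}\gamma(y_{z_j,\mu_l})^2\le C\sum_{j,l=0}^{k+1}\Theta_{z_j,\mu_l}(r,x).
\end{equation}
Neither $C$ nor the points $z_j$, $\mu_l$ depend on $(r,x)$.

\smallskip
\emph{Step 3. Comparison with the resolvent.} Let $u_t=(I+t^2L)^{-1}u$, regarded also as an element of $\cY$, and let $e=u-u_t=t^2Lu_t$. Then $e\in\dom(D)$. For $\varphi\in\dom(L)$,
\begin{align*}
t^2(L\varphi,Lu_t)_w&=(L\varphi,we)=(AD\varphi,D(we))\\
&=(D\varphi,A^*(f-Du_t))_w+(AD\varphi,D(we)-wDe).
\end{align*}
In view of \eqref{galerkin}, the last term equals $\gb_{-i,0}(\varphi,u_t-y_*)$. Hence \eqref{leibniz}, \eqref{wbounds}, and the choice of $\e$ give
\[
|\gb_{-i,0}(\varphi,u_t-y_*)|\le\Lambda c_nr^{-1}\|D\varphi\|_w\|e\|_w\le\tfrac\lambda2\|\varphi\|_{\cY}\|tLu_t\|_w.
\]
This extends to all $\varphi\in\cY$. Since $\Re\gb_{-i,0}(y,y)\ge\lambda\|y\|_{\cY}^2$, it follows that $\|u_t-y_*\|_{\cY}\le\frac12\|tLu_t\|_w$. Therefore,
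\begin{equation}\label{compare}
\|tLu_t\|_w\le2\|tLy_*\|_w\le2\gamma(y_*).
\end{equation}
We square \eqref{compare} and integrate against $dx\,dr/r$, using Lemma \ref{lWeight}\,$(i)$, \eqref{extrap}, and \eqref{telescope}. This controls the range $t<\e/\kappa$. For $t\ge\e/\kappa$ we use $\|tLu_t\|\le2\|u\|/t$. Altogether,
\begin{equation}\label{square}
\int_0^\infty\big\|tL(I+t^2L)^{-1}u\big\|^2\,\frac{dt}{t}\le C\big(\|Du\|^2+\kappa^2\|u\|^2\big),\quad u\in\dom(D).
\end{equation}
The same estimate holds for $L^*$.

\smallskip
\emph{Step 4. Conclusion.} By Theorem \ref{tMc} and \eqref{square}, the upper bound in \eqref{est} holds on $\dom(L)$. Since $\dom(L)$ is a core for $D$ and $L^{1/2}$ is closed, $\dom(D)\subseteq\dom(L^{1/2})$ and the bound extends to $\dom(D)$. The same is true for $L^*$. Thus, for $u\in\dom(L)$,
\[
\lambda\|Du\|^2\le\big|\big((L^*)^{1/2}u,L^{1/2}u\big)\big|\le C\big(\|Du\|+\kappa\|u\|\big)\big\|L^{1/2}u\big\|,
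\]
which gives the lower bound. Since $\dom(L)$ is also a core for $L^{1/2}$ \cite[Theorem V.3.35]{Ka80} and $D$ is closed, $\dom(L^{1/2})\subseteq\dom(D)$. Interchanging $L$ and $L^*$ completes the proof.
\end{proof}

\section{Covariant Schr\"odinger Operators \\ with Arbitrary Metric Connections}\label{s3}

In this section we verify Hypothesis \ref{hScale} for covariant derivatives and obtain our main result.

\begin{hypothesis}\label{hCov}
Assume Hypothesis \ref{hSet}\,$(i)$.\\
$(i)$ $E$ is a bundle of rank $N$ over $\Omega$ with a metric connection $\nabla$, and $v$ is an $L^2_{\rm loc}$ section of $\End(E)$.\\
$(ii)$ $F=T^*\Omega\otimes E$ carries the tensor product of the Levi-Civita connection and $\nabla$, and $G=F\oplus E$. The operator $D$ is the closure of
\[
u\mapsto(\nabla u,vu),\quad u\in C_0^\infty(E).
\]
$(iii)$ $A$ and $L=D^*AD$ are as in Hypothesis \ref{hSet}\,$(iv)$.
\end{hypothesis}

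Here $D(\chi u)-\chi Du=(d\chi\otimes u,0)$, so all of Hypothesis \ref{hSet} holds. Moreover, $\dom(D)\subseteq W_0^{1,2}(E)$ and $PDu=\nabla u$.

The constants in the following lemma do not depend on the connection.

\begin{lemma}\label{lSect}
Assume Hypothesis \ref{hSet}\,$(i)$ with $\kappa<1$. Let $w=w_{1,x}$, $\beta=d\log w$, and $B=B(x,R_n)$. Let $H$ be a bundle of rank $N'$ over $\Omega$ with a metric connection. Then the following hold for $\zeta\in W^{1,2}_w(H)$, with $C=C(n)$:\\
$(i)$ $\|\zeta\|_w^2\le C\|1_B\zeta\|_w^2+4|(\beta\otimes\zeta,\nabla\zeta)_w|$.\\
$(ii)$ $\beta\otimes\zeta\in W^{1,2}_w(T^*\Omega\otimes H)$ and $\|\beta\otimes\zeta\|_{1,w}\le C\|\zeta\|_{1,w}$.\\
$(iii)$ For each $\delta>0$, $\|1_B\zeta\|_w\le\delta\|\zeta\|_{1,w}$ up to $k(n,N',\delta)$ dimensions.\\
$(iv)$ $\|\zeta\|_{1,w}\le C\|\nabla\zeta\|_w$ up to $k(n,N')$ dimensions.
\end{lemma}

\begin{proof}
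In $(i)$ and $(ii)$ we may assume by density that $\zeta\in C_0^\infty(H)$.

$(i)$ By \eqref{diamag},
\[
\int|\zeta|^2\Delta w=-2\Re(\beta\otimes\zeta,\nabla\zeta)_w.
\]
By Lemma \ref{lWeight}\,$(ii)$, $\Delta w\ge\frac12w-(c_n^2+\frac12)1_Bw$, and the claim follows.

$(ii)$ By \eqref{wbounds}, $|\beta|\le c_n$ and $|\Delta\log w|\le2c_n^2$. Bochner's formula and $\Ric\ge-1$ give
\[
|\nabla\beta|^2\le\tfrac12\Delta|\beta|^2-\langle\beta,d\Delta\log w\rangle+|\beta|^2.
\]
Multiply by $\phi^2$, where $\phi\ge0$ is Lipschitz with compact support, and integrate by parts. This gives
\[
\int\phi^2|\nabla\beta|^2\le C\int\big(\phi|d\phi||\nabla\beta|+\phi|d\phi|+\phi^2\big),
\]
and hence $\int\phi^2|\nabla\beta|^2\le C\int(|d\phi|^2+\phi^2)$. Taking $\phi=w^{1/2}|\zeta|$ and using \eqref{diamag}, we obtain $\||\nabla\beta|\zeta\|_w\le C\|\zeta\|_{1,w}$. The section $\beta\otimes\zeta$ is $C^1$ with compact support, so it lies in $W^{1,2}_w$, and the product rule gives the estimate.

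$(iii)$ Suppose first that $\nabla$ is smooth, and let $T=\nabla^*\nabla$ with form domain $W_0^{1,2}(H)$. Semigroup domination (\cite{HSU77}, \cite[Ch.~VII]{Gu17}) states that $|e^{-sT}\psi|$ is bounded pointwise by the Dirichlet heat semigroup of $\Omega$ applied to $|\psi|$. It is therefore bounded by $e^{s\Delta}|\psi|$, so that
\[
|e^{-sT}\psi(x')|\le p_{2s}(x',x')^{1/2}\|\psi\|.
\]
For $0<s\le1$, the squared Hilbert--Schmidt norm of $1_Be^{-sT}$ is thus at most
\[
N'\int_Bp_{2s}(x',x')\,dx'\le CN's^{-n/2},
\]
by Proposition \ref{pHeat}. So at most $k=\lceil CN's^{-1-n/2}\rceil$ of its singular values exceed $s^{1/2}$. By the spectral theorem, $\|\psi-e^{-sT}\psi\|\le s^{1/2}\|\nabla\psi\|$. Consequently,
\begin{equation}\label{count}
\|1_B\psi\|^2\le2s\big(\|\psi\|^2+\|\nabla\psi\|^2\big),\quad\psi\in W_0^{1,2}(H),
\end{equation}
holds up to $k$ dimensions.

The same is true for a general $\nabla=\nabla^0+\alpha$. Otherwise, by Remark \ref{rDim}, the strict reverse inequality would hold for all nonzero elements of a $(k+1)$-dimensional subspace of $C_0^\infty(H)$. It would persist if $\alpha$ were replaced by a smooth skew-Hermitian form close to it in $L^2$ on the union of the supports, contradicting the smooth case. Now apply \eqref{count} to $\psi=w^{1/2}\zeta$, with $s$ small in terms of $n$ and $\delta$.

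$(iv)$ By $(i)$ and $(iii)$,
\[
\|\zeta\|_w^2\le C\delta^2\|\zeta\|_{1,w}^2+4c_n\|\zeta\|_w\|\nabla\zeta\|_w
\]
up to $k(n,N',\delta)$ dimensions. Choose $\delta$ with $C\delta^2=1/2$.
\end{proof}

\begin{theorem}\label{tMain}
Assume Hypothesis \ref{hCov}. Then
\begin{equation}
\dom\big(L^{1/2}\big)=\dom\big((L^*)^{1/2}\big)=\dom(D),
\end{equation}
and \eqref{est} holds with $C=C(n,N,\lambda,\Lambda)$. In particular, if $\Ric\ge0$, then
\begin{equation}
C^{-1}\|Du\|\le\big\|L^{1/2}u\big\|\le C\|Du\|,\quad u\in\dom(D).
\end{equation}
\end{theorem}

\begin{proof}
By Theorem \ref{tCrit}, it suffices to prove \eqref{scale} with $k$ and $K$ depending only on $n,N,\lambda,\Lambda$, since $L^*$ satisfies the same assumptions as $L$. Multiplying the metric of $M$ by $r^{-2}$ and $v$ by $r$, we may assume $r=1$ and $\kappa<1$.

Let $y\in\dom(L)\subseteq W^{1,2}_w(E)$, and put
\[
X=\|y\|_w+\|Ly\|_w,\qquad\zeta=S\nabla y\in W^{1,2}_w(F).
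\]
The identity $(wy,Ly)=(D(wy),ADy)$, \eqref{leibniz}, and \eqref{wbounds} imply
\[
\lambda\|Dy\|_w^2\le\|y\|_w\|Ly\|_w+c_n\Lambda\|y\|_w\|Dy\|_w.
\]
Hence
\begin{equation}\label{cacc}
\|Dy\|_w+\|y\|_{1,w}\le CX.
\end{equation}
By Lemma \ref{lSect}\,$(ii)$ we may take $\psi=\beta\otimes y$ in \eqref{defS}. This gives
\[
|(\beta\otimes y,\nabla y)_w|=|(\beta\otimes y,\zeta)_{1,w}|\le CX\|\zeta\|_{1,w}.
\]
Lemma \ref{lSect}\,$(i)$, applied to $y$, now yields
\[
X^2\le C\big(\|Ly\|_w^2+\|1_By\|_w^2+X\|\zeta\|_{1,w}\big).
\]
Apply Lemma \ref{lSect}\,$(iii)$ to $y$, and Lemma \ref{lSect}\,$(iv)$ to $\zeta$, which depends linearly on $y$. Up to $k(n,N,\delta)+k(n,nN)$ dimensions we obtain
\[
X^2\le C\big(\|Ly\|_w^2+\delta^2X^2+X\|\nabla\zeta\|_w\big),
\]
with $C$ independent of $\delta$. For small $\delta$ this gives $X\le C(\|Ly\|_w+\|\nabla\zeta\|_w)$. Together with \eqref{cacc}, this is \eqref{scale}.
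\end{proof}

We now specialize to $\bbR^n$. Item $(ii)$ below is the magnetic counterpart, for Dirichlet conditions, of \cite[Theorem 3.4]{GHN15}, and it is proved by the method of that paper.

\begin{corollary}\label{cEuclid}
Let $\Omega\subseteq\bbR^n$, $n\ge2$, be nonempty and open, and let $a_j$ and $V$ be as in \eqref{model}. Suppose that $(A_{j,k})$ is measurable and satisfies the bounds of Hypothesis \ref{hSet}\,$(iv)$ on $\bbC^{nN}$. Let $\mathcal W$ be the completion of $C_0^\infty(\Omega)^N$ in the norm
\[
\|u\|_{\mathcal W}=\|u\|+\sum_{j=1}^n\|(\partial_j-ia_j)u\|+\big\||V|^{1/2}u\big\|,
\]
and let $L$ be the realization of \eqref{model} with form domain $\mathcal W$. Then the following hold:\\
$(i)$ $\dom(L^{1/2})=\dom((L^*)^{1/2})=\mathcal W$, and \eqref{modelest} holds with $C=C(n,N,\theta,\lambda,\Lambda)$.\\
$(ii)$ Let $U$ be a complex $N\times N$ matrix with entries in $L^q(\Omega)+L^\infty(\Omega)$, $q>n/2$. For all large $c>0$, the form sum $L_U=L+_{\mathfrak q}(U+c)$ is m-accretive, and $\dom(L_U^{1/2})=\dom((L_U^*)^{1/2})=\mathcal W$.
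\end{corollary}

\begin{proof}
$(i)$ Apply Theorem \ref{tMain} with $\kappa=0$, $\nabla=d-i\sum_ja_j\,dx_j$, $v=|V|^{1/2}$, and the coefficient $(A_{j,k})\oplus e^{i\arg V}$, where $\arg0=0$.

$(ii)$ Let $\vartheta=n/(2q)<1$. H\"older's inequality, the Gagliardo--Nirenberg inequality for $|u|$, and \eqref{diamag} give
\begin{equation}\label{subord}
\big\||U|^{1/2}u\big\|\le C\|u\|_{\mathcal W}^{\vartheta}\|u\|^{1-\vartheta},\quad u\in\mathcal W.
\end{equation}
Thus the form of $L_U$ is bounded and coercive on $\mathcal W$ for large $c$. We absorb $c$ into $U$, and put $R_t=(I+t^2L)^{-1}$ and $\widetilde R_t=(I+t^2L_U)^{-1}$. For $t\le1$, coercivity gives $\|\widetilde R_t^*g\|_{\mathcal W}\le C\|g\|/t$, and $(i)$ gives $\|R_tu\|_{\mathcal W}\le C\|u\|_{\mathcal W}$. By \eqref{subord},
\[
\big|\big(g,R_tu-\widetilde R_tu\big)\big|=t^2\bigg|\int\big\langle\widetilde R_t^*g,UR_tu\big\rangle\bigg|\le Ct^{2-\vartheta}\|g\|\,\|u\|_{\mathcal W}.
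\]
Since $tLR_t=t^{-1}(I-R_t)$, it follows that
\[
\big\|tL_U\widetilde R_tu-tLR_tu\big\|\le Ct^{1-\vartheta}\|u\|_{\mathcal W},\quad 0<t\le1.
\]
Hence $L_U$, and likewise $L_U^*$, satisfies \eqref{square} with $\kappa=1$. Step 4 of the proof of Theorem \ref{tCrit} then applies.
\end{proof}

\begin{remark}
The proof of Theorem \ref{tMain} does not use the solution of the Kato problem in $\bbR^n$. For $\Omega=\bbR^n$, $a_j=0$, and $V=0$ it gives another proof of the theorem in \cite{AHLMT02}, in which Lemma \ref{lPert} does the work of the Carleson measure and stopping time arguments. Sections are never averaged in a local frame, and this is why the hypotheses of \cite{BM16} on the bundle are not needed.
\end{remark}

\section{The Case of Dirac Operators \\ and Differential Forms}\label{s4}

In this section $D$ is a Dirac operator or the exterior derivative, so that $Du$ no longer controls $\nabla u$ pointwise. We recall from \cite[Sects.~II.5, II.8]{LM89} that the Dirac operator $\cD$ of a smooth Dirac bundle over a complete manifold is essentially self-adjoint on $C_0^\infty$ and satisfies $\cD^2=\nabla^*\nabla+\cR$, with a Hermitian endomorphism $\cR$. This includes $\cD=d+d^*$ on complex differential forms, where $\cR$ preserves the degree.

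\begin{hypothesis}\label{hDirac}
Assume Hypothesis \ref{hSet}\,$(i)$ with $\Omega=M$, and one of the following:\\
$(i)$ $E=F=G$ is a Dirac bundle, and $D=\cD$ is its self-adjoint Dirac operator.\\
$(ii)$ $E$ is the bundle of $\ell$-forms, $0\le\ell<n$, $F=G$ is the bundle of $(\ell+1)$-forms, $D$ is the closure of $d|_{C_0^\infty(E)}$, and $\cD=d+d^*$.\\
In either case, suppose that $F$ has rank $N$ and that $\cR\ge-\kappa^2$ on $F$. Let $A$ and $L=D^*AD$ be as in Hypothesis \ref{hSet}\,$(iv)$.
\end{hypothesis}

The commutator of $D$ with $\chi$ is Clifford or exterior multiplication by $d\chi$, so Hypothesis \ref{hSet} holds with $P=I$. By essential self-adjointness and the formula for $\cD^2$, every section $\eta\in\dom(\cD)$ of $F$ belongs to $W_0^{1,2}(F)$, and
\begin{equation}\label{gaffney}
\|\nabla\eta\|^2\le\|\cD\eta\|^2+\kappa^2\|\eta\|^2.
\end{equation}

\begin{theorem}\label{tDirac}
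Assume Hypothesis \ref{hDirac}. Then \eqref{kato} and \eqref{est} hold, with $C=C(n,N,\lambda,\Lambda)$.
\end{theorem}

\begin{proof}
As before, it suffices to prove \eqref{scale} for $r=1$ and $\kappa<1$. Let $y\in\dom(L)$ and $\tau=1/c_n$, and put
\[
h=Dy,\qquad\eta=(I+\tau^2DD^*)^{-1}h,\qquad\sigma=D^*\eta.
\]
Then $\sigma\in\dom(D)$ and
\begin{equation}\label{split}
h=\eta+\tau^2D\sigma.
\end{equation}
In particular $\eta\in\ran(D)$, so $d\eta=0$ in case $(ii)$. Thus $\eta\in\dom(\cD)$ and $\cD\eta=\sigma$ in both cases. Applying \eqref{gaffney} to $w^{1/2}\eta$ gives
\begin{equation}\label{wgaffney}
\|\eta\|_{1,w}\le C\big(\|\eta\|_w+\|\sigma\|_w\big).
\end{equation}
Since $(\eta,D(w\sigma))=\|\sigma\|_w^2$, \eqref{leibniz} and \eqref{wbounds} imply
\[
\big|(\eta,D\sigma)_w-\|\sigma\|_w^2\big|\le c_n\|\eta\|_w\|\sigma\|_w.
\]
Pairing \eqref{split} with $w\eta$ and using \eqref{defS}, we therefore obtain
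\[
\|\eta\|_w^2+\tau^2\|\sigma\|_w^2\le2|(\eta,h)_w|\le2\|\eta\|_{1,w}\|Sh\|_{1,w}.
\]
With \eqref{wgaffney}, this yields $\|\eta\|_w+\|\sigma\|_w\le C\|Sh\|_{1,w}$.

Next, pair \eqref{split} with $wAh$ and use $(D(w\sigma),Ah)=(\sigma,Ly)_w$. This gives
\[
\lambda\|h\|_w^2\le\Lambda\|\eta\|_w\|h\|_w+\tau^2\|\sigma\|_w\big(\|Ly\|_w+c_n\Lambda\|h\|_w\big).
\]
Hence $\|h\|_w\le C(\|Ly\|_w+\|Sh\|_{1,w})$. Lemma \ref{lSect}\,$(iv)$, applied to $Sh$, now gives \eqref{scale}, and Theorem \ref{tCrit} applies.
\end{proof}

\begin{remark}
In two cases the bound on $\cR$ follows from the Ricci bound, after enlarging $\kappa$ by a dimensional factor. For the spin Dirac operator, $\cR$ is one quarter of the scalar curvature. On two-forms in dimension three, $\cR$ has the same eigenvalues as $\Ric$. In particular, the Maxwell operator $\operatorname{curl}A\operatorname{curl}$ satisfies \eqref{kato} on every complete oriented three-manifold with Ricci curvature bounded below.
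\end{remark}

\end{document}
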